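\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{On the arithmetic of Fano varieties of low coindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

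\begin{abstract}
By the Tsen--Lang theorem, a form of degree $d$ in more than $d^i$ variables has a nontrivial zero over the function field of a complex variety of dimension $i$. We prove a version of this theorem, for every $i$, in which the inequality involves only the dimension and the index of a Fano variety. A klt log Fano variety of dimension $n$ and coindex $\kappa$ has a rational point if its polarization is normally generated and $(\kappa+1)^i<n+2$. For hypersurfaces this is exactly the Tsen--Lang bound. If the polarization is only globally generated, $n\geq(2\kappa)^{2i-1}$ suffices. As an application, the non-klt locus of a $\QQ$-divisor of low degree on projective space has a rational point whenever it is nonempty.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a field of transcendence degree $i\geq1$ over an algebraically closed field of characteristic $0$. The basic source of $K$-rational points is the theorem of Tsen and Lang (\cite{Lan}): a hypersurface of degree $d$ in $\PP^M_K$ has one as soon as $d^i\leq M$. The proof counts equations and unknowns, and so it does not reveal which geometric feature of the hypersurface is responsible for the point.

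For $i=1$, the inequality says that a smooth hypersurface is Fano. Graber, Harris and Starr proved in \cite{GHS} that every rationally connected variety over the function field of a curve has a rational point, and by \cite{KMM} and \cite{Zha} this applies to all klt log Fano varieties. For larger $i$ one is led to the following problem, which motivates the study of higher Fano manifolds by de Jong and Starr (\cite{dJS}) and by Araujo and Castravet (\cite{AC}):

\begin{prob}
\label{problem}
For each $i$, find a geometric condition on projective varieties which amounts to $d^i\leq M$ for smooth hypersurfaces, and which implies the existence of a $K$-point when there is no Brauer obstruction.
\end{prob}

For $i=2$, de Jong, He and Starr gave a sufficient condition in terms of rational simple connectedness and very twisting surfaces (\cite{dJHS}; see also \cite{Zhu}). Checking it requires a detailed study of spaces of rational curves, and we know of no published analogue for $i\geq3$. In this paper we give an answer for all $i$ in terms of the Fano index. It involves no hypothesis on rational curves, and it allows klt singularities.

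\medskip

Let $X$ be a geometrically integral, normal, projective variety of dimension $n\geq1$ over a field of characteristic $0$, and let $H$ be an ample line bundle on $X$. For a rational number $r>0$, we say that $(X,H)$ is \emph{log Fano of index $r$} if, over the algebraic closure, there is an effective $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt and
$$-(K_X+\Delta)\sim_\QQ rH.$$
We call $\kappa:=n+1-r$ the \emph{coindex}. The line bundle $H$ is required to exist over the ground field; this is what excludes Severi--Brauer varieties. Recall that $H$ is \emph{normally generated} if its section ring is generated in degree $1$. We prove the following:

\begin{thm}
\label{mainthm}
Let $K$ have transcendence degree $i\geq1$ over an algebraically closed field of characteristic $0$, and let $(X,H)$ be log Fano over $K$, of dimension $n$ and coindex $\kappa$. Then $X(K)\neq\emptyset$ in each of the following cases:

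1) $H$ is normally generated and $(\kappa+1)^i<n+2$;

2) $H$ is globally generated and $(2\kappa)^{2i-1}\leq n$;

3) $H$ embeds $X$ as the common zero set of forms of degree at most $d$, and
$$\kappa\,(1+d+\dots+d^{i-1})<n+1.$$
\end{thm}

A smooth hypersurface of degree $d$ has $\kappa+1=d$ and is given by a form in $n+2$ variables. Thus for hypersurfaces the condition in 1) is the Tsen--Lang inequality, as Problem \ref{problem} asks. It is sharp, since the smooth hypersurface $\sum t_1^{\alpha_1}\cdots t_i^{\alpha_i}x_\alpha^d=0$, with $0\leq\alpha_1,\dots,\alpha_i<d$, has no point over $\CC(t_1,\dots,t_i)$. In the same way, for a complete intersection of $c$ hypersurfaces of degree $d$ in $\PP^M$, the condition in 3) reads $cd^i\leq M$.

Neither the number of equations of $X$ nor its codimension enters the statement. For example, take $i=d=2$ in 3). The condition $3\kappa<n+1$ holds for the spinor tenfold in $\PP^{15}$, where $\kappa=3$, and for the Cayley plane in $\PP^{26}$, where $n=16$ and $\kappa=5$. It also holds for all their klt hyperplane sections. (For the homogeneous varieties themselves the conclusion is known; see \cite{dJHS}.)

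Koll\'ar (\cite{Kol07}) showed that an arbitrarily singular hypersurface of degree $d\leq M$ in $\PP^M$ contains a geometrically irreducible subvariety, and Hogadi and Xu (\cite{HX}) showed that it contains a rationally connected one. Theorem \ref{mainthm} implies that such a subvariety can be chosen so that it inherits the Tsen--Lang property for every $i$. More generally:

\begin{cor}
\label{maincor}
Let $F$ be a field of characteristic $0$, and let $B$ be an effective $\QQ$-divisor of degree $D<M+1$ on $\PP^M_F$ such that $(\PP^M,B)$ is not klt. Then the non-klt locus contains a geometrically integral subvariety $Z$, which is either a point or log Fano, with the following property. If $K\supset F$ has transcendence degree $i\geq1$ over an algebraically closed field and $D^i<M+1$, then $Z(K)\neq\emptyset$.
\end{cor}

Let us be precise about the scope of these results. Our condition is different from the positivity of Chern characters studied in \cite{dJS} and \cite{AC}, and we prove nothing about rational points under that hypothesis. In the spirit of Hartshorne's conjecture, one expects \emph{smooth} Fano varieties whose dimension is large compared to their coindex to be weighted complete intersections (see \cite{IR} for manifolds defined by quadrics). We use no classification of this kind, and it would be false for singular varieties. Finally, we do not know whether the exponent in 2) can be lowered to $i$.

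\medskip

The proof is by induction on $i$. Write $K$ as the function field of a curve $\Gamma$ over a subfield $k$. The spaces of sections of a model of $X$ over $\Gamma$ may be reducible and badly singular. We show that they nevertheless contain, up to a finite map, a log Fano variety over $k$ whose index and coindex we can control. The sections of the paper are as follows.

In section $2$, we recall what we need about cones over log Fano varieties and about log canonical centers, and we state the hypothesis that is carried through the induction. The use of a minimal center as a Galois invariant subvariety goes back to \cite{Kol07} and \cite{HX}. The idea of creating a center out of equations of bounded degree, at a cost measured by a codimension, is that of Bertram, Ein and Lazarsfeld (\cite{BEL}).

In section $3$, we show that a resolution of $X$ has free rational curves whose anticanonical degree is nearly as large as the index predicts. We start from curves of higher genus in the smooth locus, as in the work of Jovinelly, Lehmann and Riedl (\cite{JLR}). We then degenerate them into a weighted space of pointed quasi-maps, of the kind used by Minoccheri for lines in \cite[Section 3]{Min}.

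In section $4$, we carry out the inductive step. Instead of viewing a section as a point of a large projective space, we record its values at many points of $\Gamma$, and view it as a point of the join of the corresponding fibers. This join is log Fano, and the sections have small codimension in it.

In section $5$, we deduce Theorem \ref{mainthm} and Corollary \ref{maincor}.

\section{Preliminaries}

All fields have characteristic $0$, except in the proof of Lemma \ref{frobenius}. Singularities of pairs and dimensions are computed over an algebraic closure. Results stated in the literature over $\CC$ are used over other algebraically closed fields by the Lefschetz principle.

\subsection{Log Fano varieties and their cones}

Let $(X,H)$ be log Fano of dimension $n$, index $r$ and coindex $\kappa$ over a field $F$. The klt condition is convex, so we can replace $\Delta$ by the average of its Galois conjugates. We therefore always assume that $\Delta$ is defined over $F$. We write
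$$S(X,H):=\bigoplus_{l\geq0}H^0(X,lH),\qquad C(X,H):=\Spec S(X,H).$$
The complement of the vertex in $C(X,H)$ is a $\Gm$-torsor over $X$.

\begin{lem}
\label{equations}
Assume that $H$ is globally generated. Then $\kappa\geq0$, and:

1) $S(X,H)$ is a free module over a polynomial ring in $n+1$ elements of degree $1$, with a homogeneous basis in degrees at most $\lfloor\kappa\rfloor$;

2) if $H$ is normally generated, the ideal of $X$ in the embedding given by $|H|$ is generated in degrees at most $\lfloor\kappa\rfloor+1$.
\end{lem}
\begin{proof}
By Kawamata--Viehweg vanishing, $H^j(X,lH)=0$ for $j>0$ and $l>-r$. Since $X$ has rational singularities, we also have $H^j(X,lH)=0$ for $j<n$ and $l<0$. Thus $S(X,H)$ is Cohen--Macaulay of dimension $n+1$, and its top local cohomology vanishes in degrees greater than $-\lceil r\rceil$. Its Castelnuovo--Mumford regularity is therefore at most $n+1-\lceil r\rceil=\lfloor\kappa\rfloor$. Since $n+1$ general sections of $H$ form a system of parameters, all the statements follow.
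\end{proof}

Index and coindex are additive under joins. We need this in a form that allows Galois conjugate factors.

\begin{lem}
\label{join}
Let $k_p$ be finitely many finite extensions of a field $k$, of total degree $m$. For each $p$, let $(X_p,H_p)$ be log Fano over $k_p$ of dimension $n$ and index $r$, with $H_p$ globally generated. Set
$$C:=\prod_p\Res_{k_p/k}C(X_p,H_p),\qquad J:=(C\setminus\{0\})/\Gm.$$
Then $J$ has an ample, globally generated line bundle $H_J$ such that functions of degree $l$ on $C$ define sections of $lH_J$. The pair $(J,H_J)$ is log Fano over $k$ of dimension $m(n+1)-1$ and index $mr$.
\end{lem}
\begin{proof}
The functions of degree $1$ on $C$ vanish simultaneously only at the origin. Hence $C\setminus\{0\}\to J$ is a $\Gm$-torsor, and this defines $H_J$. For the rest we may assume that $k$ is algebraically closed, so that $C$ is a product of $m$ cones.

Let $\Delta_p$ be a boundary on $X_p$ as in the definition of the index. Because $r>0$, the cone over $(X_p,\Delta_p)$ is klt (\cite[Lemma 3.1]{Kol13}). For $q$ sufficiently divisible, a trivialization of $q(K_{X_p}+\Delta_p+rH_p)$ gives a generator of the $q$-th log canonical sheaf of this cone which is homogeneous of degree $qr$. The product pair $(C,\Delta_C)$ is then klt, and its $q$-th log canonical sheaf has a generator of degree $qmr$. Descending along the torsor, we get a klt pair $(J,\Delta_J)$ with $q(K_J+\Delta_J+mrH_J)\sim0$.
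\end{proof}

\subsection{Log canonical centers}

We use the following facts about a projective log canonical (lc) pair $(J,\Theta)$ with rational coefficients.

\begin{itemize}
\item An intersection of lc centers is a union of lc centers, and minimal centers are normal. If $V$ is a union of lc centers and $A$ is a Cartier divisor with $A-(K_J+\Theta)$ ample, then $\OO_J(A)$ and $I_V(A)$ have no higher cohomology (\cite{Amb}, \cite{Fuj}).
\item If $Z$ is a minimal center, there is a klt pair $(Z,\Theta_Z)$ with $K_Z+\Theta_Z\sim_\QQ(K_J+\Theta)|_Z$ (\cite{FG}).
\end{itemize}

\begin{lem}
\label{center}
Let $(J,\Theta)$ be a geometrically integral projective pair over a field $k$ which is lc but not klt. Assume that $-(K_J+\Theta)\sim_\QQ r'H$ with $H$ an ample line bundle and $r'>0$. Then there is a unique minimal lc center $Z$, and it is defined over $k$. Moreover:

1) $H^1(J,I_Z(lH))=0$ for $l\geq0$;

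2) $r'\leq\dim Z+1$;

3) either $Z$ is a $k$-point, or $(Z,H|_Z)$ is log Fano of index $r'$.
\end{lem}
\begin{proof}
The vanishing above applies to $A=lH$ for all $l>-r'$. For $l=0$ it shows that any union of centers is connected. So two minimal centers meet, and therefore coincide. By uniqueness $Z$ is Galois invariant. This gives 1) and 3).

For $-r'<l<0$, the sheaf $\OO_J(lH)$ has no cohomology at all, and the same is then true of $\OO_Z(lH)$. Thus the Hilbert polynomial of $Z$, which is nonzero of degree $\dim Z$, has at least $\lceil r'\rceil-1$ roots. This gives 2).
\end{proof}

Our boundaries will come from ideals. Suppose that $(J,\Delta)$ is klt, that $\fa,\fb$ are nonzero ideal sheaves, and that $\fa(H)$ and $\fb(dH)$ are globally generated. Let $\lambda,\mu\geq0$ be rational numbers such that $(J,\Delta,\fa^\lambda\fb^\mu)$ is lc. Averaging many general members of the two linear systems, we obtain by Bertini's theorem an effective $\QQ$-divisor
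$$B\sim_\QQ(\lambda+d\mu)H$$
such that $(J,\Delta+B)$ is lc and has the same lc centers as $(J,\Delta,\fa^\lambda\fb^\mu)$. As $k$ is infinite, $B$ can be taken over $k$ if the data are. We will apply Lemma \ref{center} to such triples without further comment.

\begin{lem}
\label{skoda}
Let $(J,\Delta)$ be klt, and let $\fa,\fb$ be nonzero ideal sheaves which both vanish on an irreducible subvariety $T$. If $(J,\Delta,\fa^\lambda\fb^\mu)$ is lc, then $\lambda+\mu\leq\operatorname{codim}T$.
\end{lem}
\begin{proof}
Let $\rho:=\operatorname{codim}T$, and work near the generic point of $T$. There $I_T$ is integral over an ideal $\fc$ with $\rho$ generators, so $(J,\Delta,\fc^{\lambda+\mu})$ is lc. If $\lambda+\mu>\rho$, then $(J,\Delta,\fc^\rho)$ is klt. But by Skoda's theorem the multiplier ideal of $(J,\Delta,\fc^\rho)$ is contained in $\fc$ (\cite[Section 9.6]{Laz}).
\end{proof}

\subsection{Weighted cones}

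We have no good bound for the degrees of the equations of the varieties produced by the induction. For this reason we keep track of a larger variety to which they map.

\begin{defin}
Let $1\leq a\leq d$ be integers. A \emph{cone of type $(a,d)$} over $K$ is a closed subset $Y$ of an affine space $\Aff$, with coordinates $y_\alpha$ of weights $a_\alpha\in\{1,\dots,a\}$, which is the common zero set of weighted homogeneous polynomials over $K$ of positive degrees at most $d$. We set
$$\delta:=d\quad\text{if }a=1,\qquad\qquad\delta:=(a+1)d\quad\text{if }a>1.$$
A \emph{spanned map} from $(X,H)$ to $Y$ is a collection of sections $y_\alpha\in H^0(X,a_\alpha H)$ which satisfy the equations of $Y$, and such that those of weight $1$ have no common zero.
\end{defin}

A spanned map sends a $K$-point of $X$, after trivializing $H$ there, to a nonzero $K$-point of $Y$.

\begin{hyp}[Main hypothesis]
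\label{mainhyp}
Let $j\geq0$. A cone $Y$ of type $(a,d)$ over $K$ satisfies the \emph{main hypothesis at level $j$} if it receives a spanned map from a log Fano variety over $K$ whose index $r$ and coindex $\kappa$ satisfy
$$r>\kappa\,(\delta+\delta^2+\dots+\delta^j).$$
\end{hyp}

\section{The space of pointed curves}

In this section the ground field is algebraically closed, and $(X,H)$ is log Fano of dimension $n$ and index $r$, with boundary $\Delta$. Our goal is to find rational curves of degree $e$ which move in families of dimension about $re$. If $X$ is smooth, any free rational curve will do. In general a free rational curve on a resolution may meet exceptional divisors of positive discrepancy, and these lower the dimension of its family.

We begin with curves of arbitrary genus. The next two lemmas are essentially contained in \cite{JLR}; we include short proofs.

\begin{lem}
\label{amplecurve}
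There are a smooth projective connected curve $E$ and a morphism $f_0:E\to X_{\mathrm{reg}}$ such that $f_0^*T_X$ is ample.
\end{lem}
\begin{proof}
Let $(X_1,\Delta_1)$ be a small $\QQ$-factorialization of $(X,\Delta)$, let $A$ be ample on $X_1$, and let $Q$ be a nonzero torsion free quotient of $T_{X_1}$. A theorem of Ou (\cite[Theorem 1.4]{Ou}) states that, on a $\QQ$-factorial projective lc pair with $-(K+\Delta)$ nef, such a quotient has nonnegative degree on every movable class. So $c_1(Q)$ is pseudoeffective.

Suppose that $c_1(Q)\cdot A^{n-1}=0$. Then $c_1(Q)$ is numerically trivial, and hence torsion by the basepoint-free theorem. The associated cyclic cover is \'etale in codimension $1$, and it carries a nonzero reflexive differential form of degree $\operatorname{rank}Q$. This cover underlies a klt pair with $-(K+\Delta)$ nef and big, so it is rationally connected by \cite{Zha}. By \cite[Theorem 5.1]{GKKP} it has no nonzero reflexive forms of positive degree, a contradiction.

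Thus all Harder--Narasimhan slopes of $T_{X_1}$ with respect to $A$ are positive. By the Mehta--Ramanathan theorem, the same holds on a general complete intersection curve $E$ of high degree, so $T_{X_1}|_E$ is ample by \cite{Har71}. Such a curve avoids any given closed subset of codimension $2$, and so lies in $X_{\mathrm{reg}}$.
\end{proof}

Fix such a curve $E$ and a point $x\in E$.

\begin{lem}
\label{frobenius}
There are morphisms $f:E\to X_{\mathrm{reg}}$ of arbitrarily large $H$-degree such that $H^1(E,f^*T_X(-x))=0$.
\end{lem}
\begin{proof}
Spread out the data over a finitely generated subring of the ground field, and reduce at a general closed point, whose residue field is finite. The reduction of $f_0^*T_X$ is ample. On a smooth curve, ample bundles are $p$-ample (\cite[Proposition 7.3]{Har66}). So if we compose the reduction of $f_0$ with a high power of the Frobenius endomorphism of the curve, the resulting map has large degree and satisfies the required vanishing. The relative scheme of morphisms is smooth over the base at this map, and the vanishing is an open condition. Hence the map deforms to the geometric generic fiber, with the same degree and the same vanishing.
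\end{proof}

The point of Lemma \ref{frobenius} is that the genus stays fixed while the degree grows. We can now remove the genus at a bounded cost in dimension.

\begin{prop}
\label{rationalcurves}
Assume that $H$ is globally generated and that $r>1$. Let $\widetilde X\to X$ be a resolution. For every $\epsilon>0$ there is a free rational curve $u:\PP^1\to\widetilde X$ with $H\cdot u>0$ and
$$-K_{\widetilde X}\cdot u\geq(r-\epsilon)\,H\cdot u.$$
\end{prop}
\begin{proof}
The statement is invariant under extension of algebraically closed fields, so we assume that the ground field is uncountable. Let $\gamma$ be the genus of $E$, and let $f$ be as in Lemma \ref{frobenius}, of large degree $e$. Evaluation at $x$ is smooth at $[f]$. After deforming $f$, we can therefore assume that $w:=f(x)$ is a very general point. In particular $w\notin\operatorname{Supp}\Delta$, the resolution is an isomorphism over $w$, and every rational curve on $\widetilde X$ through $w$ is free (\cite[II.3.11]{Kol96}).

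The deformations of $f$ sending $x$ to $w$ form a family of dimension
$$\chi(E,f^*T_X(-x))=-K_X\cdot f-n\gamma\geq re-n\gamma.$$
Those for which the pullback of $H$ remains isomorphic to $L:=f^*H$ form a family of dimension at least $re-c$, where $c:=(n+1)\gamma$ does not depend on $e$.

\medskip

Choose homogeneous generators of $S(X,H)$, of degrees $b_\alpha$, and a point $\hat w=(\hat w_\alpha)$ of $C(X,H)$ over $w$. Choose also a local parameter $t$ and a trivialization of $L$ at $x$. Let $V$ be the affine scheme of tuples $z_\alpha\in H^0(E,L^{b_\alpha})$ which satisfy the relations of $S(X,H)$ and have $z(x)=\hat w$. Each of the maps above determines a point of $V$, from which it can be recovered. Hence $\dim V\geq re-c$.

Each space $H^0(E,L^b)$ has a basis of the form $s_{b,l}=t^l+O(t^{l+1})$, where $l$ runs through a subset of $\{0,\dots,be\}$ that contains $0$. Write
$$z_\alpha=\hat w_\alpha s_{b_\alpha,0}+\sum_{l>0}z_{\alpha,l}\,s_{b_\alpha,l},\qquad z^0_\alpha:=\hat w_\alpha+\sum_{l>0}z_{\alpha,l}\,t^l,$$
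and give the coordinate $z_{\alpha,l}$ weight $l$. For a homogeneous relation $G$, the coefficient of $t^q$ in $G(z)$ is a polynomial in the $z_{\alpha,l}$ of weighted degree at most $q$. Its part of degree $q$ is the coefficient of $t^q$ in $G(z^0)$. Passing from an ideal to its ideal of leading forms preserves dimension. Therefore the scheme $V_0$ defined by the identities $G(z^0)=0$ has
$$\dim V_0\geq\dim V\geq re-c.$$

\medskip

Since $\deg z^0_\alpha\leq b_\alpha e$, a point of $V_0$ is a graded homomorphism
$$S(X,H)\to\bigoplus_{b\geq0}H^0(\PP^1,\OO(be))$$
with value $\hat w$ at $t=0$. It is given by a morphism $u:\PP^1\to X$ with $u(0)=w$, together with a map $u^*H\to\OO(e)$ whose value at $0$ is prescribed. (This map is regular because $H$ is globally generated.) If $e':=H\cdot u$, the map $u^*H\to\OO(e)$ depends on $e-e'$ parameters. The morphism $u$ lifts uniquely to $\widetilde X$, where it is constant or free, so its pointed deformations have dimension $-K_{\widetilde X}\cdot u$. There are countably many families of such $u$, and so for one of them
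$$re-c\leq(e-e')-K_{\widetilde X}\cdot u,\qquad 0\leq e'\leq e.$$
As $r>1$ and $e$ is large, $u$ is not constant. Finally,
$$-K_{\widetilde X}\cdot u-(r-\epsilon)e'\geq\epsilon e'+(r-1)(e-e')-c\geq\min(\epsilon,r-1)\,e-c,$$
which is positive for $e$ large.
\end{proof}

\section{The space of sections}

Throughout this section, $\Gamma$ is a smooth, projective, geometrically connected curve of genus $g$ over a field $k$, and $K=k(\Gamma)$. We are given a cone $Y\subset\Aff_K$ of type $(a,d)$, and a spanned map $(y_\alpha)$ to $Y$ from a log Fano variety $(X,H)$ over $K$ of dimension $n$, index $r$ and coindex $\kappa$. We assume that
$$r>\kappa\delta.$$
Set $N:=n+1=r+\kappa$. Since $r>\kappa$ and $N\geq2$, we have $r>1$. We are going to replace these data by data of the same kind over $k$.

\medskip

Choose $k$-linear combinations $\ell_1,\dots,\ell_N$ of the coordinates of weight $1$ which have no common zero on $X$. They define a finite morphism $\ell:X\to\PP^n_K$. Over a dense open subset $\Gamma^\circ\subset\Gamma$, we can extend $(X,H)$ to a flat projective family $(\XX,\HH)$, and the $y_\alpha$ to sections of $\HH^{a_\alpha}$. By generic smoothness applied to a log resolution, we can shrink $\Gamma^\circ$ so that every fiber $(X_p,H_p)$ is log Fano of index $r$. We also arrange that $\ell_1,\dots,\ell_N$ have no common zero on $\XX$.

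Over $\bar k$, let $\widetilde\XX\to\Gamma_{\bar k}$ be a projective model with smooth total space which resolves $\XX$ over $\Gamma^\circ$. Extend the pullback of $\HH$ to a line bundle $\widetilde\HH$ on $\widetilde\XX$. After twisting by fibers over $\Gamma\setminus\Gamma^\circ$, we can assume that each $y_\alpha$ is a regular section of $\widetilde\HH^{a_\alpha}$. Let $U\subset\widetilde\XX$ be a dense open subset which maps isomorphically onto an open subset of $\XX_{\bar k}$.

\begin{lem}
\label{manysections}
Let $\eta>0$. For all large $e$, there is a family of dimension at least $(r-\eta)e$ of sections $\sigma$ of $\widetilde\XX\to\Gamma_{\bar k}$ which meet $U$ and satisfy $\deg\sigma^*\widetilde\HH\leq e-g$.
\end{lem}
\begin{proof}
We may assume $\eta<r$. Apply Proposition \ref{rationalcurves} to the geometric generic fiber, with $\epsilon=\eta/2$, and let $b$ be the $H$-degree of the resulting curve. Its deformations are free rational curves in smooth fibers, and they cover a dense open subset $U'\subset U$.

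Write $T$ for the relative tangent sheaf. The geometric generic fiber is rationally connected by \cite{Zha}. By \cite{GHS} and \cite[IV.6.10]{Kol96}, there is a section $\sigma_0$ which meets $U'$ and has $H^1(\sigma_0^*T)=0$. Attach to it $q$ of the rational curves above, in distinct fibers. The resulting comb lies in the smooth locus of $\widetilde\XX\to\Gamma_{\bar k}$. Since the teeth are free, the pullback of $T$ to the comb has no $H^1$. The comb therefore smooths to a section $\sigma$ meeting $U$, with
$$\deg\sigma^*\widetilde\HH=qb+\deg\sigma_0^*\widetilde\HH,\qquad\deg\sigma^*T\geq(r-\eta/2)\,qb+\deg\sigma_0^*T.$$
The space of sections has dimension at least $\deg\sigma^*T+n(1-g)$ at $\sigma$. It remains to take $q$ as large as the bound on the degree allows.
\end{proof}

{\bf Notation.} Fix a very ample line bundle $L_0$ on $\Gamma$ of degree $e_0\geq2$, and let $L$ be a large power of $L_0$, of degree $e$. Choose a reduced divisor $P\in|L^a\otimes L_0|$ contained in $\Gamma^\circ$, and trivialize $L$ along $P$ and at the generic point. Set
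$$m:=\deg P=ae+e_0,\qquad h:=h^0(\Gamma,L)=e+1-g,\qquad s:=N(m-h)>0.$$
Below, $O(1)$ denotes a quantity that is bounded independently of $e$.

\medskip

Let $\Aff':=\prod_{p\in P}\Res_{k(p)/k}\Aff_{k(p)}$. This is an affine space over $k$ with coordinates of weights at most $a$. Because $m>ae$, evaluation along $P$ is an injective, weight preserving linear map
$$\bigoplus_\alpha H^0(\Gamma,L^{a_\alpha})\hookrightarrow\Aff'.$$
Let $Y'\subset\Aff'$ be the image of the set of tuples $z=(z_\alpha)$ whose value at the generic point of $\Gamma$ lies in $Y$.

The image of the evaluation map is defined by equations of degree at most $a\leq d$. If $G$ is one of the equations of $Y$, then $G(z)$ lies in a finite dimensional $k$-subspace of $K$, and its coordinates there are weighted homogeneous in $z$ of the same degree as $G$. Thus $Y'$ is a cone of type $(a,d)$ over $k$. By construction, a nonzero $k$-point of $Y'$ gives a nonzero $K$-point of $Y$.

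Next, let $C$ and $(J,H_J)$ be obtained from the fibers $(X_p,H_p)$, $p\in P$, as in Lemma \ref{join}. Then $J$ has dimension $Nm-1$, and it carries a klt boundary $\Delta_J$ over $k$ with
$$-(K_J+\Delta_J)\sim_\QQ rm\,H_J.$$
The sections $y_\alpha$ define a $\Gm$-equivariant morphism $C\to\Aff'$. We consider two ideal sheaves on $J$.

\begin{itemize}
\item The ideal $\fa$ expresses that, for each $\nu=1,\dots,N$, the values of $\ell_\nu$ along $P$ are the values of a global section of $L$. It is generated by $s$ sections of $H_J$.
\item The ideal $\fb$ is generated by the equations of $Y'$. Since $H_J$ is globally generated, so is $\fb(dH_J)$.
\end{itemize}

Clearly $V(\fb)\subset V(\fa)$.

\begin{lem}
\label{dimensions}
1) We have $\dim V(\fa)=Nh-1$. In particular $\fa$ and $\fb$ are nonzero.

2) Let $\eta>0$. For $e$ large, $\dim V(\fb)\geq(r-\eta)e$.

3) The log canonical threshold of $\fa$ with respect to $(J,\Delta_J)$ is at least $s-\kappa m$.
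\end{lem}
\begin{proof}
The forms $\ell_\nu$ on the various factors define a finite surjective morphism $J\to\PP^{Nm-1}$. The set $V(\fa)$ is the preimage of the linear subspace corresponding to $H^0(\Gamma,L)^N$. This proves 1).

For 2), we work over $\bar k$. Let $\Sigma$ be the family given by Lemma \ref{manysections}. A point of $V(\fb)$ determines a tuple $z$ up to scaling, and hence a morphism $[\ell_1(z):\dots:\ell_N(z)]$ from $\Gamma$ to $\PP^n$. Consider the constructible set
$$I\subset\Sigma\times V(\fb)$$
of pairs for which this morphism agrees generically with $\ell\circ\sigma$. Since $\ell$ is finite and every $\sigma\in\Sigma$ meets $U$, the projection $I\to V(\fb)$ has finite fibers. It is therefore enough to show that $I\to\Sigma$ is surjective.

Given $\sigma\in\Sigma$, the line bundle $L\otimes\sigma^*\widetilde\HH^{-1}$ has degree at least $g$, so there is a nonzero map $\phi:\sigma^*\widetilde\HH\to L$. The tuple $z_\alpha:=\phi^{a_\alpha}(\sigma^*y_\alpha)$ is a nonzero point of $Y'$. For each geometric point $p$ of $P$, the pair $(\sigma(p),\phi(p))$ defines a point of $C(X_p,H_p)$ which maps to $z(p)$. Together these form a nonzero point of $C$ lying over $z$, and its class in $J$ is the point of $V(\fb)$ we need.

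For 3), let $\lambda_0$ be the threshold, and suppose that $\lambda_0<s-\kappa m$. Then
$$rm-\lambda_0>Nm-s=Nh>0.$$
Lemma \ref{center} applies to $(J,\Delta_J,\fa^{\lambda_0})$ with $r'=rm-\lambda_0$. It gives an lc center $Z\subset V(\fa)$ with $\dim Z+1>Nh$, which contradicts 1).
\end{proof}

We are ready for the inductive step. Equations of degree $1$ reduce the index less than those of degree $d$, so we first use as much of $\fa$ as Lemma \ref{dimensions} permits, and only then use $\fb$.

\begin{prop}
\label{step}
Let $0<\epsilon<r-\kappa\delta$. For $e$ large, either $Y'$ has a nonzero $k$-point, or $Y'$ receives a spanned map from a log Fano variety over $k$ whose index $r'$ and coindex $\kappa'$ satisfy
$$r'\geq(r-\kappa\delta-\epsilon)\,e,\qquad\kappa'\leq(\kappa\delta+\epsilon)\,e.$$
\end{prop}
\begin{proof}
Set $\eta:=\epsilon/(2d)$ and $\lambda:=\max(0,\,s-\kappa m-1)$. By Lemma \ref{dimensions}, the triple $(J,\Delta_J,\fa^\lambda)$ is klt and $V(\fb)$ is nonempty. Let $\mu>0$ be the largest number such that $(J,\Delta_J,\fa^\lambda\fb^\mu)$ is lc. It is rational, and all lc centers of this triple lie in $V(\fb)$.

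We first bound $\mu$. Apply Lemma \ref{skoda} to a component of $V(\fb)$ of largest dimension. Since $Nm=s+Nh$ and $N=r+\kappa$, we get
$$\mu\leq Nm-(r-\eta)e-\lambda=(s-\lambda)+(\kappa+\eta)e+O(1).$$
If $a=1$, then $s-\lambda\leq s=O(1)$. In any case $s-\lambda\leq\kappa m+1=a\kappa e+O(1)$. By the definition of $\delta$, in both cases
\begin{equation}
\label{mubound}
\mu\leq\Big(\frac{\kappa\delta}{d}+\eta\Big)e+O(1).
\end{equation}

Set $r':=rm-\lambda-d\mu$. We have $rm-\lambda\geq\min(rm,Nh)\geq rh$. By \eqref{mubound},
$$r'\geq(r-\kappa\delta-d\eta)\,e+O(1),$$
and so $r'\geq(r-\kappa\delta-\epsilon)e>0$ for $e$ large. Therefore Lemma \ref{center} applies to $(J,\Delta_J,\fa^\lambda\fb^\mu)$. Let $Z\subset V(\fb)$ be the minimal center. It is defined over $k$, and the coordinates of $\Aff'$ restrict to sections of powers of $H_J|_Z$ which satisfy the equations of $Y'$. Those of weight $1$ have no common zero. If $Z$ is a point, we obtain a nonzero $k$-point of $Y'$. Otherwise $(Z,H_J|_Z)$ is log Fano of index $r'$, with a spanned map to $Y'$.

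It remains to bound its coindex. By Lemma \ref{skoda} again, $Z$ has codimension at least $\lambda+\mu$ in $J$. Hence
$$\kappa'=\dim Z+1-r'\leq(Nm-\lambda-\mu)-(rm-\lambda-d\mu)=\kappa m+(d-1)\mu.$$
Now $m=ae+O(1)$, and $a\leq\delta/d$ in both cases of the definition of $\delta$. So \eqref{mubound} gives
$$\kappa'\leq(\kappa\delta+(d-1)\eta)\,e+O(1),$$
which is at most $(\kappa\delta+\epsilon)e$ for $e$ large.
\end{proof}

\section{Weighted cones and rational points}

We can now run the induction. The only arithmetic input is at its last step, so we state the result over a general base field.

\begin{thm}
\label{cones}
Let $k_0$ be a field of characteristic $0$ over which every smooth, projective, geometrically rationally connected variety has a rational point. Let $K$ have transcendence degree at most $j$ over $k_0$. Then every cone over $K$ that satisfies the main hypothesis at level $j$ has a nonzero $K$-point.
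\end{thm}
\begin{proof}
Let $Y$ be the cone, and let $(X,H)$ be the log Fano variety of Hypothesis \ref{mainhyp}. All the data are defined over a subfield of $K$ which is finitely generated over $k_0$. Since $\kappa\geq0$, the hypothesis at level $j$ implies the hypothesis at lower levels. So we can assume that $K$ is finitely generated, of transcendence degree exactly $j$, and argue by induction on $j$.

If $j=0$, then $K$ is finite over $k_0$. A resolution $\widetilde X$ of $X$ is geometrically rationally connected by \cite{Zha}, and so is $\Res_{K/k_0}\widetilde X$. The latter has a $k_0$-point. Thus $X(K)\neq\emptyset$, and $Y$ has a nonzero $K$-point.

Let $j>0$. Choose an intermediate field $k$ of transcendence degree $j-1$ over $k_0$ which is algebraically closed in $K$. Then $K=k(\Gamma)$ and $r>\kappa\delta$, as in section $4$. The main hypothesis can be written as
$$r-\kappa\delta>\kappa\delta\,(\delta+\dots+\delta^{j-1}),$$
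where the sum is empty if $j=1$. Choose $\epsilon>0$ so small that
$$r-\kappa\delta-\epsilon>(\kappa\delta+\epsilon)(\delta+\dots+\delta^{j-1}).$$
The cone $Y'$ of section $4$ has the same type as $Y$, and so the same $\delta$. By Proposition \ref{step}, for $e$ large it either has a nonzero $k$-point or satisfies the main hypothesis at level $j-1$. By induction it has a nonzero $k$-point in both cases. This gives a nonzero $K$-point of $Y$.
\end{proof}

By \cite{GHS}, the hypothesis on $k_0$ holds for $k_0=\Omega(t)$ with $\Omega$ algebraically closed. It also holds for pseudo algebraically closed fields, by definition. The proof below therefore applies equally to fields of transcendence degree $i-1$ over a pseudo algebraically closed field of characteristic $0$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The field $K$ has transcendence degree $j:=i-1$ over a subfield $\Omega(t)$. Since $r=n+1-\kappa$, the inequality of the main hypothesis at level $j$ is
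\begin{equation}
\label{final}
\kappa\,(1+\delta+\dots+\delta^{i-1})<n+1.
\end{equation}
By Theorem \ref{cones}, it suffices in each case to find a cone $Y$ satisfying \eqref{final} which receives a spanned map from $(X,H)$, and whose nonzero $K$-points give $K$-points of $X$.

In case 3), let $Y$ be the affine cone over the embedded variety $X$. It has type $(1,d)$, so $\delta=d$, and \eqref{final} is the assumption.

In case 1), Lemma \ref{equations} shows that $X$ is cut out by forms of degree at most $d:=\lfloor\kappa\rfloor+1$. Since
$$\kappa\,\big(1+(\kappa+1)+\dots+(\kappa+1)^{i-1}\big)=(\kappa+1)^i-1<n+1,$$
we are in case 3).

In case 2), set $a:=\lfloor\kappa\rfloor$. If $a=0$, then $S(X,H)$ is a polynomial ring by Lemma \ref{equations}, and $X\simeq\PP^n_K$. Otherwise, $S(X,H)$ is generated by $n+1$ elements of degree $1$ together with a basis over the polynomial ring they generate. The basis elements have degree at most $a$. The relations are generated by the multiplication table of the basis, so they have degree at most $2a$. Thus $Y:=C(X,H)$ is a cone of type $(a,2a)$, and $\delta\leq2a(a+1)\leq4\kappa^2$. As $\kappa\geq1$, the left side of \eqref{final} is at most
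$$2\kappa\,(4\kappa^2)^{i-1}=(2\kappa)^{2i-1}\leq n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $t\leq1$ be the log canonical threshold of $B$. Apply Lemma \ref{center} to $(\PP^M,tB)$, with $r'=M+1-tD>0$. The minimal center $Z$ is defined over $F$ and lies in the non-klt locus of $(\PP^M,B)$. If $Z$ is a point, we are done.

Otherwise, let $c\geq1$ be the codimension of $Z$. Then $(Z,\OO_Z(1))$ is log Fano of dimension $n=M-c$ and coindex $\kappa=tD-c\geq0$. By part 1) of Lemma \ref{center}, $\OO_Z(1)$ is normally generated. If $D^i<M+1$, then
$$(\kappa+1)^i+(c-1)\leq(\kappa+c)^i\leq D^i<M+1,$$
that is, $(\kappa+1)^i<n+2$. Part 1) of Theorem \ref{mainthm} now gives $Z(K)\neq\emptyset$.
\end{proof}

\end{document}
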